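\documentclass[12pt]{amsart}
\title{Rosy fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[mathscr]{euscript}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Chara}{\operatorname{Char}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Mm}{\mathbb{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{Claim*}{Claim}
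\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}{Corollary}
\renewcommand{\thecorA}{\Alph{corA}}

\begin{document}

\begin{abstract}
We prove that a rosy field of positive characteristic, large or not, has projective absolute Galois group and only finitely many solvable Galois extensions of each degree.
Consequently the absolute Galois groups of large rosy fields of characteristic $p$ are exactly the small projective groups.
In every characteristic, the henselizations of a large rosy field are real closed or separably closed.
Our methods also prove Shelah's conjecture on NIP fields in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a field with absolute Galois group $\Gal_K$.
One calls $K$ {\bf large} if a $K$-curve has infinitely many $K$-points as soon as it has a smooth one, and {\bf virtually large} if it has a large finite extension.
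A profinite group is {\bf small} if it has finitely many open subgroups of each index, and $K$ is {\bf bounded} if $\Gal_K$ is small.
Kaplan, Matthews, and Walsberg proved that virtually large rosy fields are bounded~\cite{KMW}.
Earlier, Pillay and Walsberg had shown that $\Gal_K$ is small and projective when $K$ is large and simple~\cite{PW}.
The projectivity argument rests on the independence theorem, which rosy theories lack.
In positive characteristic we obtain projectivity, and boundedness for solvable extensions, from rosiness alone.

\begin{thmA}\label{thm:rosy}
Let $K$ be a rosy field of positive characteristic.
\begin{enumerate}[leftmargin=*]
\item\label{solv} Each finite extension of $K$ has only finitely many solvable Galois extensions of any given degree.
In particular $K$ is bounded if $\Gal_K$ is prosolvable.
\item\label{proj} $\Gal_K$ is projective.
\end{enumerate}
\end{thmA}

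For simple fields, finiteness of the set of Artin--Schreier extensions is due to Kaplan, Scanlon, and Wagner~\cite{KSW}.
The rest of Theorem~\ref{thm:rosy} appears to be new even for simple fields.
For virtually large fields it sharpens the theorem of~\cite{KMW} to an exact description of the possible Galois groups.

\begin{corA}\label{cor:groups}
Fix a prime $p$.
A profinite group is the absolute Galois group of a virtually large rosy field of characteristic $p$ if and only if it is small and projective.
\end{corA}

One step in the proof works in all characteristics.

\begin{thmA}\label{thm:hens}
Suppose that $K$ is rosy, and is virtually large or of positive characteristic.
Then the henselization of any non-trivial valuation on $K$ is separably closed or real closed.
\end{thmA}

It was known that valuations on perfect large rosy fields have divisible value group, and in positive characteristic algebraically closed residue field~\cite{KMW}.
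This used work of Krupi\'nski~\cite{Kr}, who built on Koenigsmann's construction of definable valuations from subgroups.
Dittmann proved the analogue of Theorem~\ref{thm:hens} for large $\mathrm{NSOP}_\infty$ fields in the appendix to~\cite{PW}.

\medskip
Our replacement for the independence theorem is purely algebraic.

\begin{thmA}\label{thm:cosets}
Let $K$ be an infinite field of positive characteristic and $H$ be a subgroup of $K^\times$ of finite index $n$.
Suppose that every valuation on $K$ has infinite residue field and $n$-divisible value group.
Then $K^\times \subseteq aH + bH$ for all $a, b \in K^\times$.
\end{thmA}

The case $b = -a$ holds in any infinite field~\cite{BS,Tu}, and the full conclusion holds for definable $H$ in simple fields~\cite{PSW}.
Some hypothesis on valuations is needed: if $H$ is the group of cubes in $\overline{\Ff}_2((t))^\times$, then $t^2 \notin H + tH$.

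\medskip
Conant, Freitag, Terry, and Ye recently proved that infinite stable fields of positive characteristic are separably closed~\cite{CFTY}.
Their key observation is that suitable powers of Frobenius fix all $\ell$th power classes, and we use it in Sections~\ref{section:trees} and~\ref{section:nip}.
Together with the tools developed for Theorem~\ref{thm:cosets}, it settles the positive characteristic case of Shelah's conjecture on NIP fields.
The conjecture was known for dp-finite fields~\cite{Jo-dp}; see~\cite{DHK} for an earlier approach through multiplicative subgroups.

\begin{thmA}\label{thm:nip}
An infinite $\mathrm{NIP}$ field of positive characteristic is separably closed or has a non-trivial definable henselian valuation.
In particular it is large.
\end{thmA}

\begin{corA}\label{cor:nip}
An infinite field of positive characteristic which is rosy and $\mathrm{NIP}$ is separably closed.
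\end{corA}

This generalizes the theorem of~\cite{CFTY} just mentioned.
As superrosy fields are perfect, it also proves in positive characteristic the conjecture of Ealy, Krupi\'nski, and Pillay that infinite superrosy NIP fields are algebraically or real closed~\cite{EKP}.

\medskip
One would like to show that all infinite rosy fields are bounded and pseudo real closed~\cite{Kr,KMW}, and we fall short of this.
Without largeness we do not bound the number of Galois extensions with a given non-abelian simple group.
We do not produce points on arbitrary curves.
Finally, only Theorem~\ref{thm:hens} covers characteristic zero, since the other proofs use Frobenius or finite additive subgroups.

\subsection*{Conventions}
Definable sets may have parameters.
In characteristic $p$ we write $\wp(x) = x^p - x$.
We write $\cO_v$ for the ring of a valuation $v$, and identify valuations with the same ring.
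Finite extensions of $K$ are interpretable in $K$, so they inherit rosiness and NIP.
Random variables take finitely many values, and $\Ee$ denotes expectation.

\section{Proofs of Theorem~\ref{thm:rosy}\eqref{solv} and Theorem~\ref{thm:hens}}\label{section:trees}

Let $\mathcal{E}$ be a definable family of equivalence relations on a definable set $X$.
For an arbitrary $S \subseteq X$ put $\rk(S) \ge 0$ if $S \neq \emptyset$, and $\rk(S) \ge d + 1$ if some member of $\mathcal{E}$ has infinitely many classes $C$ with $\rk(S \cap C) \ge d$.
The only property of rosy structures that we need is the following~\cite[Section~5]{EO}.

\begin{fact}\label{fact:rank}
In a rosy structure $\rk(X)$ is finite for all $X$ and $\mathcal{E}$.
\end{fact}

The next lemma is a variant of the tree construction of~\cite{KMW} which needs no topology.

\begin{lemma}\label{lem:thick}
Work in a sufficiently saturated rosy structure.
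Let $\Gamma$ be a definable group acting definably on $X$, let $Y \subseteq X$ be nonempty and type-definable, and let $E$ be a definable equivalence relation on $X$.
Call an $E$-class $C$ {\bf thick} if each finite subset of $Y$ is moved into $C \cap Y$ by some element of $\Gamma$.
Then only finitely many classes are thick.
\end{lemma}

\begin{proof}
Let $\mathcal{E}$ consist of the $\Gamma$-translates of $E$, so that $\rk$ is $\Gamma$-invariant.
Suppose that $C_0, C_1, \ldots$ are distinct thick classes.
We build countable sets $S_d \subseteq Y$ with $\rk(S_d) \ge d$, contradicting Fact~\ref{fact:rank}.
Let $S_0$ be a singleton.
Given $S_d$, saturation provides $\gamma_j \in \Gamma$ with $\gamma_j(S_d) \subseteq C_j \cap Y$.
Take $S_{d + 1} = \bigcup_j \gamma_j(S_d)$.
\end{proof}

\begin{lemma}\label{lem:index}
Let $K$ be a rosy field of characteristic $p > 0$ and $\ell \neq p$ be prime.
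Then $K^\times/(K^\times)^\ell$ and $K/\wp(K)$ are finite.
\end{lemma}

\begin{proof}
We may assume that $K$ is infinite and sufficiently saturated.
We treat two cases together.
\begin{enumerate}[label=(\roman*)]
\item $G = K^\times$, $H = (K^\times)^\ell$, $\lambda = \ell$, $\sigma(x) = x^{p^{\ell - 1}}$, and $t(x, a) = x + a$.
\item $G = (K, +)$, $H = \wp(K)$, $\lambda = p$, $\sigma(x) = x^p$, and $t(x, a) = ax$.
\end{enumerate}
Let $\sim$ be congruence modulo $H$, where in case (i) $\{0\}$ is a further class.
In both cases $G/H$ has exponent dividing $\lambda$, and $\sigma(x) \sim x$ for all $x \in K$.
Let $P = \bigcap_j \sigma^j(K)$, a type-definable perfect subfield.
By saturation every $\sim$-class meets $P$.
Assume for a contradiction that $G/H$ is infinite.

\begin{Claim*}
There is a finite $S \subseteq P$ such that any $x, y \in K$ with $t(x, a) \sim t(y, a)$ for all $a \in S$ are equal.
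\end{Claim*}

Suppose not, and fix a finite $S \subseteq P$.
Take a counterexample for $\sigma^{-j}(S)$ and apply $\sigma^j$.
This gives distinct $x, y \in \sigma^j(K)$ with $t(x, a) \sim t(y, a)$ for all $a \in S$.
By saturation we may take $x, y \in P$.
In case (ii), for each $c \in P$ the map $a \mapsto (x - y)a + c$ moves $S$ into $(c + H) \cap P$.
In case (i), $x + a$ and $y + a$ are nonzero for $a \in S$, and for each $c \in P^\times$ the map $a \mapsto c(x + a)/(y + a)$ moves $S$ into $cH \cap P$.
So every coset of $H$ is thick for $Y = P$ and the action of $\mathrm{PGL}_2(K)$ on $K \cup \{\infty\}$, with $\{\infty\}$ added as a class.
This contradicts Lemma~\ref{lem:thick} and proves the claim.

\medskip
We have $t(\sigma^j(x), a) \sim t(x, \sigma^{-j}(a))$ for $a \in S$.
By the claim,
\[
y = \sigma^j(x) \quad \Longleftrightarrow \quad t(y, a) \sim t(x, \sigma^{-j}(a)) \text{ for all } a \in S.
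\]
Hence the maps $\sigma^j$ are uniformly definable.
Write $G$ additively and put $\tau_j = \sigma^{\lambda^j}$.
The subgroups $H_j = (\tau_j - 1)G$ are then uniformly definable.
Now
\[
\tau_{j + 1} - 1 = (\tau_j - 1)(1 + \tau_j + \cdots + \tau_j^{\lambda - 1}),
\]
and the second factor acts on $G/H$ as $\lambda$, that is, as zero.
So $H_{j + 1} \subseteq (\tau_j - 1)H$.
As $\tau_j - 1$ has finite kernel, $H_{j + 1}$ has infinite index in $H_j$.
Let $\mathcal{E}$ consist of the congruences modulo the members of a definable family of subgroups containing every $H_j$.
Then $\rk$ is translation invariant and $\rk(H_j) \ge \rk(H_{j + 1}) + 1$ for all $j$, contradicting Fact~\ref{fact:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rosy}\eqref{solv}]
Let $L/K$ be finite.
Apply Lemma~\ref{lem:index} to $L$ and to $L(\mu_\ell)$.
By Artin--Schreier and Kummer theory, $L$ has finitely many cyclic extensions of each prime degree.
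A solvable Galois extension is a tower of such extensions, so the result follows by induction on the degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hens}]
By Theorem~\ref{thm:rosy}\eqref{solv}, or by~\cite{KMW} when $K$ is virtually large, each finite extension of $K$ has finitely many cyclic extensions of each prime degree.
Suppose that the henselization $K^h$ of a non-trivial valuation is neither separably closed nor real closed.
By the Artin--Schreier theorem $K^h(\sqrt{-1})$ is not separably closed.
So it has a finite separable extension $F$ with a cyclic extension of prime degree $\ell$, and we may assume that $\mu_\ell \subseteq F$ if $\ell \neq \Chara(K)$.
This cyclic extension is generated by a root of $f(x) = x^\ell - a$, or of $f(x) = \wp(x) - a$ if $\ell = \Chara(K)$.
Let $L \subseteq F$ be a finite extension of $K$ containing $a$, $\sqrt{-1}$, and $\mu_\ell$.
Restrict the henselian valuation $v$ of $F$ to $L$, and let $\mm$ be the maximal ideal of the restriction.

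We find a definable $B \subseteq L$ such that $0 \in B$, $v$ is bounded below on $B$, and $B + h \subseteq B$ whenever $v(h)$ is large enough.

Suppose first that $\ell \neq \Chara(K)$.
The group $T = L^\times \cap (F^\times)^\ell$ is a finite union of cosets of $(L^\times)^\ell$, hence definable.
It contains $-1$ but not $a$, and by Hensel's lemma it contains $1 + I$, where $I = \ell^2 \mm$.
Let $B = \{x \in L : f(x) \in aT\}$, so $0 \in B$.
If $a/x^\ell \in I$ then $f(x) \in T$, so $v$ is bounded below on $B$.
Since $a \notin T$, no $x \in L$ satisfies $f(x) \in aI$, so $v(f(x))$ is bounded above.
Hence once $v(h)$ is large enough we have $f(x + h)/f(x) \in 1 + I$ for all $x \in B$, as required.

Now suppose that $\ell = \Chara(K)$.
The group $T = L \cap \wp(F)$ is definable for the same reason, and it contains $\mm + \wp(L)$ but not $a$.
Thus $v(f(x)) \le 0$ for all $x \in L$.
Let $B = \{x \in L : a^2/f(x) \notin T\}$, so $0 \in B$.
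When $v(x)$ is sufficiently negative we have $a^2/f(x) \in \mm$, so $v$ is bounded below on $B$.
If $h$ and $a^2h$ lie in $\mm$ then
\[
\frac{a^2}{f(x)} - \frac{a^2}{f(x + h)} = \frac{a^2 \wp(h)}{f(x)f(x + h)} \in \mm,
\]
so $B + h \subseteq B$.

In either case $J = \{h \in L : B + h = B\}$ is a definable additive subgroup which contains a nonzero ideal and is contained in $B$.
Pass to a sufficiently saturated elementary extension of $(L, v)$.
As $v$ is bounded below on $J$, the index of $J$ is infinite.
Any finite set can be moved into any coset of $J$ by an invertible affine map.
This contradicts Lemma~\ref{lem:thick}.
\end{proof}

\section{Proof of Theorem~\ref{thm:cosets}}\label{section:cosets}

In this section and the next, $K$ is infinite of characteristic $p > 0$ and $k$ is a finite subfield.
Every valuation on $K$ is trivial on $k$.
The valuations on $K$, including the trivial one, form a compact space under the topology generated by the sets $\{v : v(x) \ge 0\}$ and their complements.

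Let $\cS$ be the set of nonzero finite $k$-subspaces of $K$.
For $U, U' \in \cS$ let $UU'$ be the span of the products $uu'$.
Let $[U]$ be the function $v \mapsto \min v(U)$, and let $(x) = [kx]$ for $x \in K^\times$.
Writing $\wedge$ and $\vee$ for pointwise minimum and maximum, we have
\[
[UU'] = [U] + [U'] \qquad \text{and} \qquad [U + U'] = [U] \wedge [U'].
\]
So the differences $[U] - [U']$ form a lattice-ordered abelian group $\cD$.
This is the classical group of divisibility of the Kronecker function ring.
Put $D^+ = D \vee 0$, $D^- = (-D)^+$, and $|D| = D^+ + D^-$.
The support $\{v : D(v) \neq 0\}$ of $D \in \cD$ is clopen.
We call $E, E' \in \cD$ {\bf disjoint} if $E \wedge E' = 0$; in particular they are then nonnegative.
For $E \ge 0$ let $G_E$ be the group of those $D$ with $|D| \le mE$ for some $m \ge 1$.
By Riesz decomposition $G_{E \vee E'} = G_E + G_{E'}$, and $G_E$ is generated by the elements between $0$ and $E$.

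\begin{lemma}\label{lem:spaces}
Let $\cF \subseteq \cD$ and $X \subseteq K^\times$ be finite.
There are $V_D \in \cS$ for $D \in \cF$ such that $|V_D| \ge |X|$, the difference $[V_D] - D$ is independent of $D$, and
\[
V_D + V_{D'} = V_{D \wedge D'} \qquad \text{and} \qquad xV_D = V_{D + (x)}
\]
whenever $x \in X$ and the indices lie in $\cF$.
\end{lemma}

\begin{proof}
Suppose that $(x) \ge [U]$.
Then $x^{-1}U$ generates the unit ideal of $k[x^{-1}U]$, since otherwise Chevalley's theorem would give a valuation which is positive on $x^{-1}U$.
Hence $x^d \in \sum_{i = 1}^d x^{d - i}U^i$ for some $d \geq 1$.
It follows that $xZ \subseteq UZ$ for $Z = (kx + U)^{d - 1}$.
Multiplying finitely many such $Z$, we see that $[U] = [U']$ implies $UZ = U'Z$ for some $Z \in \cS$.

Now write each $D \in \cF$ as $[U_D] - [U]$ with a common $U$.
Each of the finitely many required identities holds for the $U_D$ after applying $[\,\cdot\,]$.
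So they all hold for $V_D = U_DZ$ with a suitable $Z$, which we may multiply by a large member of $\cS$.
\end{proof}

Choose such a family for each pair $(\cF, X)$.
Fix an ultrafilter on the set of pairs which contains, for each pair, the set of all larger pairs, and write $\lim$ for limits along it.
Any finitely many of the identities above hold for almost all pairs, and we use them without comment.
Note that $D \le D'$ gives $V_{D'} \subseteq V_D$.
Note also that the sum of independent uniform elements of $V_D$ and $V_{D'}$ is uniform on $V_{D \wedge D'}$.

\medskip
A random nonnegative element $E$ of $\cD$ is {\bf $\eps$-sparse} if $\Pr[E(v) > 0] \le \eps$ for every valuation $v$.

\begin{lemma}\label{lem:proj}
Let $E$ be $\eps$-sparse and $f$ be a vector in a Hilbert space.
Let $P_e$ be commuting orthogonal projections, indexed by the values $e$ of $E$, such that $P_{e_1} \cdots P_{e_s} f = 0$ whenever $e_1 \wedge \cdots \wedge e_s = 0$.
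Then $\Ee \|P_E f\|^2 \le \eps \|f\|^2$.
\end{lemma}

\begin{proof}
Write $f$ as an orthogonal sum $\sum_I f_I$, where $P_e$ fixes $f_I$ for $e \in I$ and kills it for $e \notin I$.
If $\Pr[E \in I] > \eps$ then $\bigwedge I = 0$ by sparseness, so $f_I = 0$.
Hence $\Ee\|P_E f\|^2 = \sum_I \Pr[E \in I] \, \|f_I\|^2 \le \eps\|f\|^2$.
\end{proof}

\begin{lemma}\label{lem:sparse}
Suppose that every valuation on $K$ has infinite residue field and $n$-divisible value group.
Let $\eps > 0$ and $m \ge 1$.
\begin{enumerate}[leftmargin=*]
\item There are random distinct $\pi_1, \ldots, \pi_m \in K^\times$ such that $\sum_i |(\pi_i)| + \sum_{i < j} |(\pi_i - \pi_j)|$ is $\eps$-sparse.
\item For each $x \in K^\times$ there is a random $x' \in x(K^\times)^n$ such that $|(x')|$ is $\eps$-sparse.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\delta > 0$.
For each $v$, lifting a finite subspace of the residue field gives a member of $\cS$ of size at least $1/\delta$ whose nonzero elements are $v$-units.
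By compactness finitely many of these, $W_1, \ldots, W_s$, serve all $v$.
Let $W = W_1 \cdots W_s$.
Given $U \in \cS$ and $v$, the space $UW$ contains a subspace $uW_i$ all of whose nonzero elements have value $[UW](v)$.
So the elements of larger value form a subspace of index at least $1/\delta$.
Thus a uniform element $w$ of $UW$ satisfies $v(w) = [UW](v)$ with probability at least $1 - \delta$.

For (1), take $w_0, \ldots, w_m$ independent and uniform in $W$.
For each $v$, with probability at least $1 - (m + 1)^2\delta$ all the $w_i$ and all their differences have value $[W](v)$.
Condition on the $w_i$ being nonzero and distinct, which only increases this probability, and put $\pi_i = w_i/w_0$.

For (2), compactness gives $y_1, \ldots, y_t \in K^\times$ such that each $v$ satisfies $nv(y_i) = v(x)$ for some $i$.
Let
\[
D = \bigwedge_i \big( (y_i) + |n(y_i) - (x)| \big).
\]
Checking at each $v$ shows that $nD = (x)$.
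Write $D = [UW] - [U'W]$, take uniform nonzero $w \in UW$ and $w' \in U'W$, and put $x' = x(w'/w)^n$.
For each $v$ we have $v(x') = 0$ with probability at least $1 - 2\delta$.
\end{proof}

We prove Theorem~\ref{thm:cosets} by constructing random elements $x, y$ such that the cosets of $x$, $y$, and $x + y$ are nearly uniform and independent.
The Cauchy--Schwarz step is modelled on the Daboussi--K\'atai argument for multiplicative functions~\cite{Ka}.

\begin{proof}[Proof of Theorem~\ref{thm:cosets}]
Take $k = \Ff_p$.
Let $\chi, \chi_1, \chi_2, \chi_3$ range over the complex characters of $K^\times/H$, all extended by zero at $0$.
Define $g_\chi \colon \cD \to \Cc$ by $g_\chi(D) = \lim \Ee_{x \in V_D} \chi(x)$.
Then $g_\chi = 1$ when $\chi$ is trivial, and
\begin{equation}\label{eq:eigen}
g_\chi(D + (x)) = \chi(x) g_\chi(D).
\end{equation}
Fix an invariant mean $\Mm$ on the abelian group $\cD$.
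The bounded functions on $\cD$, with the form $\Mm(g\bar h)$, give a Hilbert space on which $\cD$ acts unitarily by translations $T_D$.
Let $Q_E$ be the projection onto the $G_E$-invariant vectors.
These projections commute, and $Q_EQ_{E'} = Q_{E \vee E'}$.

Fix $\eps > 0$ and $m \ge 1/\eps$.
Apply Lemma~\ref{lem:sparse}(2), with $\eps/n$, to a representative of each coset of $H$, and add the resulting elements $|(x')|$.
We get an $\eps$-sparse $E_1$ such that $G_{E_1}$ always contains $(x)$ for some $x$ in each coset.
Let $E_2$ be an independent copy of $E_1$.
Independently take $\pi_1, \ldots, \pi_m$ as in Lemma~\ref{lem:sparse}(1), and let $Z$ be the $\eps$-sparse sum appearing there.
Put
\[
R_1 = (E_1 - E_2 - Z)^+ \qquad \text{and} \qquad R_2 = (E_2 - E_1 - Z)^+.
\]

\begin{Claim*}
If $\chi$ is non-trivial then $\Ee\|Q_{R_i}g_\chi\|^2 \le 2\eps$ for $i = 1, 2$.
\end{Claim*}

By symmetry take $i = 1$, and condition on $E_1$.
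Choose $(x) \in G_{E_1}$ with $\chi(x) \neq 1$.
Then $Q_{E_1}g_\chi = Q_{E_1}T_{(x)}g_\chi = \chi(x)Q_{E_1}g_\chi$, so $Q_{E_1}g_\chi = 0$.
If $\bigwedge_j e_j = 0$ then $\bigvee_j (E_1 - e_j)^+ = E_1$.
So the claim follows from Lemma~\ref{lem:proj}, applied to $E_2 + Z$ and $P_e = Q_{(E_1 - e)^+}$.

\medskip
For each outcome of $(E_1, E_2, \pi_1, \ldots, \pi_m)$, the mean ergodic theorem gives independent random elements $D_i \in G_{R_i}$, $i = 1, 2$, such that
\begin{equation}\label{eq:ergodic}
\| \Ee_{D_i} T_{D_i} g_\chi - Q_{R_i} g_\chi \| \le \eps \quad \text{for all } \chi.
\end{equation}
After adding a multiple of $R_i$ we may assume $D_i \ge 0$.
Put $A_i = E_i + D_i$ and $B_j = E_1 \wedge (E_2 + (\pi_j))$.
If $D_1(v) > 0$ then $D_2(v) = 0$ and $E_1(v) > E_2(v) + v(\pi_j)$.
If $D_2(v) > 0$ then $D_1(v) = 0$ and $E_2(v) + v(\pi_j) > E_1(v)$.
Therefore
\begin{equation}\label{eq:meet}
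A_1 \wedge (A_2 + (\pi_j)) = B_j,
\end{equation}
and the right side does not involve $D_1$ or $D_2$.
Define
\[
t(\chi_1, \chi_2, \chi_3) = \Ee \, \Mm_D \lim \Ee_{x, y, j} \, \chi_1(x) \chi_2(\pi_j y) \chi_3(x + \pi_j y).
\]
Here the outer expectation is over all the choices made so far, and $x \in V_{D + A_1}$, $y \in V_{D + A_2}$, and $j \in \{1, \ldots, m\}$ are uniform and independent.
By~\eqref{eq:meet}, for fixed $j$ the element $x + \pi_j y$ is uniform on $V_{D + B_j}$.
Write the restriction of $\chi_3$ to $V_D$ as its mean plus a function $f_D$.
Then $f_D$ has mean zero and normalized $L^2$-norm at most $1$.
This splits $t$ into a main term and an error term.

\medskip
The main term is
\[
\Ee \, \Mm_D \, \Ee_j \; g_{\chi_1}(D + A_1) \, g_{\chi_2}(D + A_2 + (\pi_j)) \, g_{\chi_3}(D + B_j).
\]
Only the $i$th factor involves $D_i$.
If $\chi_i$ is non-trivial for some $i \in \{1, 2\}$, average over $D_i$ first.
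By~\eqref{eq:ergodic} and the claim, the main term then has absolute value at most $\sqrt{2\eps} + \eps$.
If $\chi_1$ and $\chi_2$ are trivial, the main term is $\Mm(g_{\chi_3})$.
This is $1$ if $\chi_3$ is trivial, and otherwise it is $0$ by~\eqref{eq:eigen}.

\medskip
We turn to the error term.
By Cauchy--Schwarz in $(x, y)$,
\[
\big| \Ee_{x, y, j} \, \chi_1(x) \chi_2(\pi_j y) f_{D + B_j}(x + \pi_j y) \big|^2 \le \frac{1}{m} + \frac{1}{m^2} \sum_{i \neq j} |\kappa_{ij}|,
\]
where $\kappa_{ij} = \Ee_{x, y} \, f_{D + B_i}(x + \pi_i y) \overline{f_{D + B_j}(x + \pi_j y)}$.
Choose an integer $N \geq 1$ so large that $C = N(E_1 + E_2 + Z)$ satisfies $B_i + C \ge A_1 + A_2 + 2Z$ for every $i$ and every outcome.
This is possible as $B_i \ge -Z$ and $D_1, D_2 \in G_{E_1 + E_2}$.
Note that $C$ is $3\eps$-sparse.
For $e \ge 0$ let $P_e$ be the projection on $L^2(V_D)$ which averages over translations by $V_{D + e}$.

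Let $w \in V_{D + B_i + C}$ and $u = w/(\pi_i - \pi_j)$.
Then $u \in V_{D + A_1 + A_2 + Z}$, so $u \in V_{D + A_2}$ and $\pi_j u \in V_{D + A_1}$.
The substitution $(x, y) \mapsto (x - \pi_j u, y + u)$ therefore preserves the distribution of $(x, y)$.
It fixes $x + \pi_j y$ and adds $w$ to $x + \pi_i y$.
Averaging over $w$ gives $|\kappa_{ij}| \le \|P_C f_{D + B_i}\|$.
If $\bigwedge_s e_s = 0$ then $\sum_s V_{D + e_s} = V_D$, so the product of the $P_{e_s}$ kills $f_D$.
Hence invariance of $\Mm$ and Lemma~\ref{lem:proj} give
\[
\Ee \, \Mm_D \lim \|P_C f_{D + B_i}\|^2 = \Mm_D \lim \Ee \|P_C f_D\|^2 \le 3\eps.
\]
So the error term has absolute value at most $(\eps + \sqrt{3\eps})^{1/2}$.

\medskip
We have shown that as $\eps \to 0$, $t(\chi_1, \chi_2, \chi_3)$ tends to $1$ if all three characters are trivial and to $0$ otherwise.
Let $a, b, c \in K^\times$.
By orthogonality of characters, the averaged probability that $x \in aH$, $\pi_j y \in bH$, and $x + \pi_j y \in cH$ tends to $n^{-3}$.
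In particular $aH + bH$ meets $cH$, and so contains $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rosy}\eqref{proj}]
We may assume that $K$ is infinite.
A profinite group is projective if and only if it has cohomological dimension at most $1$, and $\mathrm{cd}_p(\Gal_K) \le 1$ holds in any field of characteristic $p$~\cite[I.3.4, I.5.9, II.2.2]{Se}.
So fix a prime $\ell \neq p$.

Let $L/K$ be finite.
By Theorem~\ref{thm:hens} every non-trivial valuation on $L$ has separably closed henselization, hence divisible value group and algebraically closed residue field.
By Lemma~\ref{lem:index} we can apply Theorem~\ref{thm:cosets} to $(L^\times)^\ell$.
So for each $a \in L^\times$, every element of $L^\times$ has the form $x^\ell - ay^\ell$.
The same then holds over any algebraic extension of $K$.

Let $F$ be the fixed field of an $\ell$-Sylow subgroup of $\Gal_K$, so $\mu_\ell \subseteq F$.
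Each finite separable extension of $F$ is a tower of cyclic extensions $F'(a^{1/\ell})/F'$ of degree $\ell$.
Since $x^\ell - ay^\ell$ is a norm, each step has surjective norm map, hence trivial relative Brauer group.
Thus $\Br(F) = 0$, so $H^2(\Gal_F, \Zz/\ell\Zz) = 0$ and $\mathrm{cd}_\ell(\Gal_K) \le 1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
One direction combines~\cite{KMW} with Theorem~\ref{thm:rosy}\eqref{proj}.
Conversely, every projective group is the absolute Galois group of a perfect PAC field of characteristic $p$~\cite[Cor.~23.1.2]{FJ}.
PAC fields are large, and bounded PAC fields are simple~\cite{CP}, hence rosy.
\end{proof}

\section{Proof of Theorem~\ref{thm:nip}}\label{section:nip}

We need three known results.
They are, in order, \cite[Cor.~4.4, 4.5]{KSW}, the main result of~\cite{Jo} for domains, and a theorem of H.-U.~Simon~\cite{Si}.

\begin{fact}\label{fact:ksw}
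An infinite $\mathrm{NIP}$ field of characteristic $p > 0$ contains $\overline{\Ff}_p$ and has no finite separable extension of degree divisible by $p$.
\end{fact}

\begin{fact}\label{fact:johnson}
An $\mathrm{NIP}$ integral domain of positive characteristic is a henselian local ring.
\end{fact}

\begin{fact}\label{fact:simon}
Suppose that $f \colon \{0, 1\}^M \to \{0, 1\}$ has sensitivity at most $s$, that is, each point has at most $s$ neighbors at which $f$ takes a different value.
Then $f$ depends on at most $s4^s$ coordinates.
\end{fact}

The first lemma does not use NIP.

\begin{lemma}\label{lem:finite}
Let $\theta$ be a homomorphism from $\cD$ to an abelian group.
Suppose that among any $M$ pairwise disjoint elements at least one lies in $\ker \theta$.
Let $\cK = \{D : G_{|D|} \subseteq \ker \theta\}$.
Then there are valuations $v_1, \ldots, v_s$ with $s < M$ such that $\cK$ is the set of $D$ vanishing at every $v_i$.
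\end{lemma}

\begin{proof}
Let $Y$ be the closed set of valuations at which all members of $\cK$ vanish.
Suppose that $D$ vanishes on $Y$.
As $\cK$ is closed under $|\cdot|$ and sums, compactness gives a nonnegative $E \in \cK$ whose support contains that of $D$.
For each $v$ there is $m$ with $|D|(v) \le mE(v)$.
Indeed, otherwise the coarsening of $v$ by the convex subgroup generated by $E(v)$ would lie in the support of $D$ but not in that of $E$.
By compactness a single $m$ works for all $v$.
So $D \in \cK$, and $\cK$ consists exactly of the elements vanishing on $Y$.

Suppose that $w_1, \ldots, w_M \in Y$ have pairwise incomparable rings.
For $i \neq j$ choose $y_{ij} \in \cO_{w_j} \setminus \cO_{w_i}$, and put $B_i = \bigwedge_{j \neq i} (y_{ij})^-$.
The elements $E_i = (B_i - \sum_{j \neq i} B_j)^+$ are pairwise disjoint, and $E_i(w_i) > 0$.
So each $G_{E_i}$ has a nonnegative element outside $\ker \theta$, a contradiction.
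By Dilworth's theorem $Y$ is a union of fewer than $M$ chains.
The intersection of the rings in a chain is a valuation ring, and it belongs to $Y$ since $Y$ is closed.
These intersections give the $v_i$, because an element vanishing at a valuation vanishes at its coarsenings.
\end{proof}

From now on $K$ is NIP, $\ell \neq p$ is prime, and $H = (K^\times)^\ell$.
By Fact~\ref{fact:ksw} we have $\overline{\Ff}_p^{\times} \subseteq H$.
By NIP there is $N \ge 2$ for which there are no $x_I, y_j \in K$ and $z_j \in K^\times$, indexed by $I \subseteq \{1, \ldots, N\}$ and $1 \le j \le N$, such that
\begin{equation}\label{eq:ip}
x_I + y_j \in z_j H \quad \Longleftrightarrow \quad j \in I.
\end{equation}
Put $r = N2^N$, $M = 2r4^{2r} + 1$, and $\eps = 1/(2M)$.

\begin{lemma}\label{lem:majority}
The finite field $k$ can be chosen so that $|k| > 2M$ and, for each $V \in \cS$, some coset $c(V)$ of $H$ contains more than $(1 - \eps)|V|$ elements of $V$.
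\end{lemma}

\begin{proof}
Let $\sigma(x) = x^{p^{\ell - 1}}$, so $\sigma$ preserves each coset of $H$.
Choose $a_1, \ldots, a_N \in \overline{\Ff}_p$ whose $\sigma$-orbits have distinct prime lengths.
We claim that for each $x \in K$ there is $j$ such that $x + a_j$ and $x + \sigma(a_j)$ lie in the same coset of $H$.
If $x \in \overline{\Ff}_p$, any $j$ making both nonzero will do.
Suppose that the claim fails for some $x \notin \overline{\Ff}_p$.
Given $I$, the Chinese remainder theorem provides $e \ge 0$ with $\sigma^e(a_j) = a_j$ for $j \in I$ and $\sigma^{e + 1}(a_j) = a_j$ for $j \notin I$.
Let $x_I = \sigma^e(x)$.
Then $x_I + a_j$ is $\sigma^e(x + a_j)$ when $j \in I$, and $\sigma^e(x + \sigma(a_j))$ otherwise.
So~\eqref{eq:ip} holds with $y_j = a_j$ and $z_j = x + a_j$, a contradiction.

Let $k$ be a finite field containing all $a_j$, with $|k|$ sufficiently large in terms of $N$.
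Fix $V \in \cS$, and let $zH$ be a coset whose density $\alpha$ in $V$ is maximal.
By the claim, for each nonzero $(x, y) \in V^2$ there is $j$ such that $x + a_j y$ and $x + \sigma(a_j)y$ lie in the same coset.
For fixed $j$ and uniform $(x, y)$, these two elements are independent and uniform in $V$, so they lie in the same coset with probability at most $\alpha$.
Hence $\alpha \ge 1/(2N)$.

Suppose that $\alpha \le 1 - \eps$.
The indicator function $f$ of $V \cap zH$ is invariant under $k^\times$, which acts freely on the non-trivial additive characters of $V$.
By Parseval its non-trivial Fourier coefficients have absolute value at most $\eta = (|k| - 1)^{-1/2}$.
Therefore $|\Ee_{x, y}(f(x + y) - \alpha)u(x)u'(y)| \le \eta$ whenever $|u|, |u'| \le 1$.
Choose all $x_I$ and $y_j$ independently and uniformly in $V$, and let $z_j = z$.
The indicator of~\eqref{eq:ip} is a product of $r$ factors of the form $f(x_I + y_j)$ or $1 - f(x_I + y_j)$.
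Replace these by their means one at a time.
Each replacement changes the expectation by at most $\eta$.
So~\eqref{eq:ip} holds with probability at least $\min(1/(2N), \eps)^r - r\eta > 0$, a contradiction.
\end{proof}

Fix this $k$, and form $\cS$, $\cD$, and the spaces $V_D$ over it.
Our aim is to recover valuations from the function $c$.
This is in the spirit of the flag functions of Bogomolov and Tschinkel~\cite{BT}.

\begin{lemma}\label{lem:up}
Let $D \in \cD$ and let $E_1, \ldots, E_r$ be pairwise disjoint.
For almost all $(\cF, X)$ there is $i$ with $c(V_{D + E_i}) = c(V_D)$.
\end{lemma}

\begin{proof}
Suppose that there is no such $i$, and reindex the $E_i$ by the $r$ pairs $(I, j)$.
Let $B_{I, j}$ be $0$ if $j \in I$ and $E_{I, j}$ otherwise.
Choose independent uniform elements $x_I \in V_{D + \sum_j B_{I, j}}$ and $y_j \in V_{D + \sum_I B_{I, j}}$.
By disjointness the meet of these two indices is $D + B_{I, j}$, so $x_I + y_j$ is uniform on $V_{D + B_{I, j}}$.
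As $r\eps < 1$, with positive probability $x_I + y_j \in c(V_{D + B_{I, j}})$ for all $I$ and $j$.
Then~\eqref{eq:ip} holds with $z_jH = c(V_D)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:hom}
There is a homomorphism $\Theta \colon \cD \to K^\times/H$ with $\Theta([U]) = c(U)$ for all $U \in \cS$.
\end{lemma}

\begin{proof}
Let $\mu_\ell$ now denote the complex $\ell$th roots of unity, and fix a character $\chi \colon K^\times/H \to \mu_\ell$.
Such characters separate points.
So it suffices to find a homomorphism $\theta$ on $\cD$ with $\theta([U]) = \chi(c(U))$ for all $U$.
Let $\Omega$ be the set of functions $h \colon \cD \to \mu_\ell$ such that for all $D$:
\begin{enumerate}[label=(\alph*)]
\item $h(D + (x)) = \chi(x)h(D)$ for all $x \in K^\times$, and
\item if $E_1, \ldots, E_r$ are pairwise disjoint then $h(D + E_i) = h(D)$ for some $i$.
\end{enumerate}
By Lemma~\ref{lem:up}, $\Omega$ contains $D \mapsto \lim \chi(c(V_D))$.
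It is compact and translation invariant, so it carries an invariant Radon probability measure.
Fix $h$ in the support of this measure.

We first check that $h$ also satisfies (b) with $-E_i$ in place of $E_i$.
As the support is invariant, it suffices to see that the open set
\[
O = \{h' \in \Omega : h'(-E_i) \neq h'(0) \text{ for all } i\}
\]
is null.
Apply Poincar\'e recurrence to each translation $T_{E_i}$.
For almost every $h'$ we get integers $n_i \ge 1$ with $h'(n_iE_i) = h'(-E_i)$ for all $i$.
If such an $h'$ were in $O$, it would violate (b) for the elements $n_iE_i$.

Now let $E_1, \ldots, E_M$ be pairwise disjoint and $D \in \cD$.
Consider the function $J \mapsto h(D + \sum_{i \in J} E_i)$ on the cube of subsets of $\{1, \ldots, M\}$.
By the two forms of (b), the indicator of each of its fibers has sensitivity at most $2r$.
By Fact~\ref{fact:simon} each such indicator is independent of some coordinate, so its $M$-fold mixed difference vanishes.
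Hence
\[
(T_{E_1} - 1) \cdots (T_{E_M} - 1)h = 0.
\]
Choose a maximal ideal of the group ring $\Cc[\cD]$ containing the annihilator of $h$.
Reduction modulo this ideal gives a homomorphism $\theta$ from $\cD$ to the multiplicative group of an extension field of $\Cc$.
By (a) we have $\theta((x)) = \chi(x)$, and by the last display $\theta$ satisfies the hypothesis of Lemma~\ref{lem:finite}.

Let $v_1, \ldots, v_s$ be as in that lemma, and let $U \in \cS$.
For each $i$ the elements $u \in U$ with $v_i(u) > [U](v_i)$ form a proper $k$-subspace.
As $|k| > 2M$, these subspaces cover less than half of $U$.
So some $u \in U \cap c(U)$ avoids all of them.
Then $(u) - [U]$ vanishes at every $v_i$, whence $\theta([U]) = \theta((u)) = \chi(c(U))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nip}]
Suppose first that $H \neq K^\times$ for some prime $\ell \neq p$.
As $[V_D] - D$ is independent of $D$, we have $c(V_{D + E}) = c(V_D)\Theta(E)$.
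So by Lemma~\ref{lem:up} we may apply Lemma~\ref{lem:finite} to $\Theta$, obtaining $\cK$ and $v_1, \ldots, v_s$ with $s < M$.
Let $R = \bigcap_i \cO_{v_i}$.
If $x \in R^\times$ then $(x) \in \cK$, so $xH = \Theta((x))$ is trivial.
Thus $R \neq K$.

We claim that $x \in K^\times$ lies in $R$ if and only if $\Theta((x)^- \wedge (y)^-) = 1$ for all $y \in K^\times$.
Note that $x \in R$ if and only if $(x)^- \in \cK$, which gives one direction.
For the other, let $0 \le E \le (x)^-$ and write $E = [U] - [U']$.
As $|k| > 2M$, there are $u \in U$ and $u' \in U'$ which attain the minimum value at every $v_i$.
Put $y = u'/u$.
Then $E$ and $(x)^- \wedge (y)^-$ agree at every $v_i$, so $\Theta(E) = 1$.
Such $E$ generate $G_{(x)^-}$, so $(x)^- \in \cK$, proving the claim.

Now $(x)^- \wedge (y)^- = [k + kx + ky] - [k + kx] - [k + ky]$.
So a nonzero $x$ lies in $R$ if and only if
\[
c(k + kx + ky) = c(k + kx) \, c(k + ky) \quad \text{for all } y \in K^\times.
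\]
This is a first-order condition, because $k$ is finite and $c(U)$ is the coset containing most of $U$.
So $R$ is definable, and by Fact~\ref{fact:johnson} it is henselian and local.
The localizations of a finite intersection of valuation rings at its maximal ideals are among those rings~\cite[\S 3.2]{EP}.
Hence $R$ is a non-trivial definable henselian valuation ring.

In general, suppose that $K$ is not separably closed.
By Fact~\ref{fact:ksw} and Kummer theory there are a finite extension $L/K$ and a prime $\ell \neq p$ with $(L^\times)^\ell \neq L^\times$.
By the above $L$ has a non-trivial definable valuation.
Its restriction to $K$ is non-trivial and definable, and it is henselian by Fact~\ref{fact:johnson}.
Finally, separably closed fields and non-trivially henselian fields are large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nip}]
A non-trivial valuation ring has infinitely many additive cosets, and each is thick for the affine group.
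By Lemma~\ref{lem:thick} no such ring is definable in a rosy field.
Now apply Theorem~\ref{thm:nip}.
\end{proof}

\begin{thebibliography}{CFTY}

\bibitem[BS]{BS} V.~Bergelson and D.~B.~Shapiro, \emph{Multiplicative subgroups of finite index in a ring}, Proc. Amer. Math. Soc. \textbf{116} (1992).

\bibitem[BT]{BT} F.~Bogomolov and Y.~Tschinkel, \emph{Commuting elements in Galois groups of function fields}, in Motives, Polylogarithms and Hodge Theory, International Press, 2002.

\bibitem[CP]{CP} Z.~Chatzidakis and A.~Pillay, \emph{Generic structures and simple theories}, Ann. Pure Appl. Logic \textbf{95} (1998).

\bibitem[CFTY]{CFTY} G.~Conant, J.~Freitag, C.~Terry, and J.~Ye, \emph{Progress on the stable fields conjecture}, arXiv:2611.31356.

\bibitem[DHK]{DHK} K.~Dupont, A.~Hasson, and S.~Kuhlmann, \emph{Definable valuations induced by multiplicative subgroups and NIP fields}, arXiv:1704.02910.

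\bibitem[EKP]{EKP} C.~Ealy, K.~Krupi\'nski, and A.~Pillay, \emph{Superrosy dependent groups having finitely satisfiable generics}, Ann. Pure Appl. Logic \textbf{151} (2008).

\bibitem[EO]{EO} C.~Ealy and A.~Onshuus, \emph{Characterizing rosy theories}, J. Symbolic Logic \textbf{72} (2007).

\bibitem[EP]{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[FJ]{FJ} M.~D.~Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[Jo1]{Jo-dp} W.~Johnson, \emph{Dp-finite fields VI: the dp-finite Shelah conjecture}, preprint, 2020.

\bibitem[Jo2]{Jo} W.~Johnson, \emph{Henselianity in NIP $\Ff_p$-algebras}, Model Theory \textbf{1} (2022), arXiv:2111.02095.

\bibitem[KMW]{KMW} E.~Kaplan, A.~Matthews, and E.~Walsberg, \emph{Building trees in large fields}, arXiv:2607.16942.

\bibitem[KSW]{KSW} I.~Kaplan, T.~Scanlon, and F.~O.~Wagner, \emph{Artin--Schreier extensions in NIP and simple fields}, Israel J. Math. \textbf{185} (2011).

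\bibitem[Ka]{Ka} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta Math. Hungar. \textbf{47} (1986).

\bibitem[Kr]{Kr} K.~Krupi\'nski, \emph{Superrosy fields and valuations}, Ann. Pure Appl. Logic \textbf{166} (2015).

\bibitem[PSW]{PSW} A.~Pillay, T.~Scanlon, and F.~O.~Wagner, \emph{Supersimple fields and division rings}, Math. Res. Lett. \textbf{5} (1998).

\bibitem[PW]{PW} A.~Pillay and E.~Walsberg, \emph{Galois groups of large simple fields}, with an appendix by P.~Dittmann, arXiv:2011.10018.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Si]{Si} H.-U.~Simon, \emph{A tight $\Omega(\log\log n)$-bound on the time for parallel RAM's to compute nondegenerated Boolean functions}, Inform. and Control \textbf{55} (1982).

\bibitem[Tu]{Tu} G.~Turnwald, \emph{Multiplicative subgroups of finite index in a division ring}, Proc. Amer. Math. Soc. \textbf{120} (1994).

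\end{thebibliography}

\end{document}
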